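# From exceptional skein relations to tilting modules in large characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give presentations by generators and relations of the categories of tilting modules of $F_4$, $E_6$, $E_7$ and $E_8$, valid in every sufficiently large characteristic $p$. The relations are the classical identities of the Albert algebra, of its cubic norm, of the Freudenthal triple system and of the Lie algebra $E_8$. The bound on $p$ does not depend on the number of strands. The proof combines a splitting theorem in characteristic zero with a general theorem which carries presentations to almost all primes.

## 1 Introduction

A skein theory describes the invariant tensors of a group by diagrams and local relations. For the classical groups this is the content of the two fundamental theorems of invariant theory, which De Concini and Procesi proved in arbitrary characteristic [DP]. In characteristic zero, Schwarz treated $G_2$ and $\mathrm{Spin}_7$ [Sc], and Kuperberg treated the groups of rank two [Ku]. In characteristic $p$, the category one expects to obtain is that of tilting modules. This has been established for $SL_n$ by Elias [El] and for $Sp_4$ by Bodish [Bo].

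For $F_4,E_6,E_7,E_8$ the candidate relations have long been known. They were studied by Cvitanović [Cv], Deligne [De2], Vogel [Vo] and Thurston [Th]. Gandhi, Savage and Zainoulline proved that the diagrams of type $F_4$ give all the invariants in characteristic zero, and left open the completeness of the relations [GSZ]. For the adjoint representations, even the evaluation of closed diagrams appears as a conjecture in the work of Morrison, Snyder and Thurston [MST].

Our aim is to show that these relations present the tilting modules for all but finitely many primes (Theorem 3). The difficulty is uniformity. A computation over $\mathbb Q$ can be reduced modulo almost every prime, but the excluded primes depend on the computation. We need one finite set of primes for all diagrams, including those with many more than $p$ strands, where the category is not semisimple.

The argument starts from the characteristic zero case. We know no published proof of that case, so we give one. It uses integrals with unbounded denominators, and therefore cannot be reduced modulo $p$. We retain only finitely many of its consequences, and control the others by a finite resolution. We do not compute the resulting bound on $p$, and we do not treat small primes or quantum groups.

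Several ingredients are borrowed.

- Splitting an object of a tensor category by adjoining vectors is a method of Deligne [De1].
- The reductions of section 4 adapt the classical coordinatization arguments [SV, Br, YA].
- Trace arguments for composition algebras in tensor categories go back to Rost [Ro].
- Our projectors are analogues of those of Jones and Wenzl [We].
- The use of cohomological vanishing to compute invariants in characteristic $p$ follows Donkin [Do].

In section 2 we define the skein categories. Section 3 shows that certain vectors can be adjoined to a tensor category without killing any morphism. In section 4 we use these vectors to settle characteristic zero. Section 5 contains the passage to characteristic $p$.

## 2 Skein categories

**Preliminaries**

A *tensor category* over a field $K$ is a $K$-linear, additive, idempotent complete, symmetric monoidal category with duals. It need not be abelian, and $\mathrm{End}(\mathbf 1)$ may be any commutative algebra. A *vector* of an object $X$ is a morphism $\mathbf 1\to X$.

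Traces and dimensions are categorical. A sum over dual bases $\varepsilon_i,\varepsilon^i$ stands for the coevaluation. An identity written with variables means the equality of morphisms obtained by complete polarization. Throughout, $m\in\{1,2,4,8\}$.

**Definition 1.** We consider four types of structure on an object $V$.

**(A)** A nondegenerate symmetric form and a product such that $(xy,z)$ is totally symmetric, with
$$\dim V=3m+2,\qquad \sum\varepsilon_i\varepsilon^i=0,\qquad x(xx)=\tfrac16(x,x)x .$$

**(B)** Cubic forms $N$ on $V$ and $N^*$ on $V^*$. Write $x^\#\in V^*$ and $\xi^\#\in V$ for their gradients, and $x\times y=(x+y)^\#-x^\#-y^\#$. We require
$$\dim V=3m+3,\quad x^{\#\#}=N(x)x,\quad \xi^{\#\#}=N^*(\xi)\xi,\quad \sum(x\times\varepsilon_i)\times\varepsilon^i=(m+2)x .$$

**(C)** A nondegenerate alternating form $\omega$ and a symmetric $4$-linear form $q$. Define $t$ and $d$ by
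$$\omega(t(x,y,z),w)=q(x,y,z,w),\qquad d(x,y)z=t(x,y,z)+\omega(x,z)y+\omega(y,z)x .$$
We require that $d(x,y)$ be a derivation of $t$, and that
$$\dim V=6m+8,\qquad \operatorname{tr}\big(d(x,y)d(z,w)\big)=-(2m+8)\,\omega(d(x,y)z,w).$$

**(L)** A Lie bracket and a nondegenerate invariant symmetric form. With $h=3m+6$, we require
$$\dim V=\frac{2(h+1)(5h-6)}{h+6},\qquad \operatorname{tr}(\mathrm{ad}\,x)^2=2h(x,x),\qquad \operatorname{tr}(\mathrm{ad}\,x)^4=(h+6)(x,x)^2 .$$

Each type has a classical *model* over $\mathbb Q$. Let $J$ be the Jordan algebra of Hermitian $3\times3$ matrices over the split composition algebra of dimension $m$.

- The model of (A) is the traceless part of $J$, with the trace form and the traceless part of the Jordan product.
- The model of (B) is $J$ with its determinant.
- The model of (L) is the split Lie algebra $F_4,E_6,E_7$ or $E_8$, with long roots of squared length $2$.
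- The model of (C) is the degree one part of this Lie algebra, graded by a long coroot. Its normalization is given in Lemma 6.

Let $G$ be the automorphism group scheme of the model. For $m=8$ the models of (A), (B), (C), (L) have dimensions $26,27,56,248$. Their groups $G$ are the split simply connected groups $F_4,E_6,E_7,E_8$ [SV, Br].

**Definition 2.** Fix a type and $m$, and let $K$ have characteristic $0$ or at least $5$. The *skein category* $\mathcal S_K$ is the tensor category freely generated by a structure of that type.

Before adding sums and summands, its morphisms are linear combinations of diagrams built from the structure tensors, modulo the relations of Definition 1. The inverse of a bilinear form counts as one of the structure tensors. In characteristic zero, and modulo almost every prime, the model defines an evaluation functor
$$\mathrm{ev}:\mathcal S_K\longrightarrow \mathrm{Rep}(G_K).$$

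We record two consequences of the relations. In type (A), polarization gives
$$y(xx)+2x(xy)=\tfrac16\big((x,x)y+2(x,y)x\big). \tag{2.1}$$

In type (C), identify $S^2V$ with $\mathfrak{sp}(V)$ by letting $xy$ act as $z\mapsto\omega(x,z)y+\omega(y,z)x$. Then $\operatorname{tr}(a\circ xy)=-2\omega(ax,y)$ for $a\in\mathfrak{sp}(V)$. The map $d$ becomes a self-adjoint endomorphism of $S^2V$, and the trace relation reads
$$d^2=\nu d,\qquad \nu=m+4=(h+6)/3. \tag{2.2}$$

## 3 Adjoining vectors, integrals and projectors

In sections 3 and 4 the ground field is $\mathbb C$. An *extension* of a tensor category is a faithful linear symmetric tensor functor out of it.

For an object $X$ of $\mathcal C$, let $\mathcal C[x]$ be the category with the same objects and with morphism spaces $\bigoplus_n\mathrm{Hom}(S^nX\otimes A,B)$. Its morphisms are the polynomials in a new vector $x$ of $X$. The functor $\mathcal C\to\mathcal C[x]$ is faithful, which justifies computing with variables.

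To impose equations on $x$, we divide by the tensor ideal they generate and complete under idempotents. We say that $x$ *can be adjoined* if the resulting functor is still faithful.

**Lemma 1.** *Let $p_1,\dots,p_r$ be scalar polynomials in $x\in X$, and let $c_i\in\mathbb C$. Suppose there is a scalar formal series $F(\xi)$ in $\xi\in X^*$ with $F(0)=1$ and $p_i(\partial)F=c_iF$. Then a vector with $p_i(x)=c_i$ can be adjoined.*

**Proof.** The map $\varphi\mapsto(\varphi(\partial)F)(0)$ sends morphisms of $\mathcal C[x]$ to morphisms of $\mathcal C$. It fixes the morphisms of $\mathcal C$ and kills the multiples of $p_i-c_i$. $\Box$

**Lemma 2.** *A vector $x$ can be adjoined in each of the following cases:*

1. *$(x,x)=1$, in an object of positive integer dimension with a nondegenerate symmetric form;*
2. *$(x,x)=2$ and $(xx,x)=0$, in type (A);*
3. *$N(x)=1$, in type (B);*
4. *$q(x,x,x,x)=-3$, in type (C).*

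**Proof.** In case 1 take $F=\sum a_s(\xi,\xi)^s$, with $a_0=1$ and $a_{s-1}=2s(2s+\dim X-2)a_s$.

In the other cases, let $P$ be the algebra generated by the corresponding polynomials on the dual. We identify $V^*$ with $V$ in types (A) and (C), and use $N^*$ in type (B). We claim that the operators $p_i(\partial)$ preserve $P$, and act by formulas independent of $\mathcal C$. By the chain rule, it suffices to evaluate the contractions of $p_i$ with derivatives of the generators.

*Type (A).* From (2.1) we get
$$(xx)(xx)=\tfrac16\big(2(xx,x)x-(x,x)xx\big),\qquad \sum\varepsilon_i(\varepsilon^iy)=\tfrac1{12}(\dim V+2)\,y .$$
Thus the $P$-span of $x$ and $xx$, which contains the gradients, is closed under products and has scalar products in $P$. The Hessians are multiples of the identity and of multiplication by $x$. Their contractions, and that of the third derivative, are evaluated by the second formula and by $\sum\varepsilon_i\varepsilon^i=0$.

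*Type (B).* There are three contractions. The adjoint identity gives $N(\xi^\#)=N^*(\xi)^2$. The last relation of (B) shows that the other two are a multiple of $N^*(\xi)$ and a constant.

*Type (C).* Put $x'=t(x,x,x)$, $Q=\omega(x',x)$ and $D=d(x,x)$, so that $Dx=x'$. The derivation rule gives $Dx'=3t(x,x,x')$, while the definition gives $Dx'=t(x,x,x')-2Qx$. Comparing, and then applying $D$ twice more, we find
$$Dx'=-3Qx,\quad t(x,x,x')=-Qx,\quad t(x,x',x')=Qx',\quad t(x',x',x')=-9Q^2x. \tag{3.1}$$
Let $T=d-1$ be the endomorphism of $S^2V$ given by $q$. Up to constants, the five contractions are:

- $q(x',x',x',x')$;
- $\langle x'x',T^2(xx)\rangle$;
- $\langle xx,T^3(xx)\rangle$;
- the partial trace of $T^2$, evaluated on $x,x'$;
- $\operatorname{tr}T^2$.

By (2.2), $T^2$ and $T^3$ are combinations of $1$ and $T$. The partial trace of $T$ vanishes, because $q$ is symmetric and $\omega$ is alternating. The claim now follows from (3.1).

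It therefore suffices to find $F$ in the complexified model, as a series in the generators of $P$. There the generators are algebraically independent, so the equations for the coefficients of $F$ are the same as in $\mathcal C$.

The model has a Hermitian form for which these generators are, up to scalars, the complex conjugates of the $p_i$. In types (A) and (B), use the Euclidean real form of $J$. In type (C), use a form invariant under a maximal compact subgroup of $G$, and the uniqueness of the invariant quartic [SK].

For the Fischer scalar product, $p_i(\partial)$ is then adjoint to multiplication by a generator, so it preserves $P^\perp$ as well as $P$. It thus commutes with the orthogonal projection on $P$. Choose a solution $x_0$ of the equations in the model, and let $F$ be the degreewise projection of $\exp\langle x_0,\xi\rangle$. $\Box$

For the rest of this section $\mathfrak g$ is a structure of type (L). Put
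$$\Omega(a\otimes b)=\sum[\varepsilon_i,a]\otimes[\varepsilon^i,b].$$
Viewed as an operator, $\Omega(x\otimes x)$ is $-(\mathrm{ad}\,x)^2$.

**Lemma 3.** *We have $S^2\mathfrak g=Y\oplus Y'\oplus\mathbf 1$, where $\Omega$ acts by $2$, $-\nu$ and $-2h$ respectively.*

**Proof.** The form splits off $\mathbf 1$, since $\dim\mathfrak g\neq0$. Polarizing the quartic relation and using the quadratic one gives
$$6\operatorname{tr}\big((\mathrm{ad}\,x)^2(\mathrm{ad}\,y)^2\big)+2h([x,y],[x,y])=(h+6)\big(2(x,x)(y,y)+4(x,y)^2\big).$$
On the complement of $\mathbf 1$ this says $3\Omega^2+h\Omega=2(h+6)$, that is, $(\Omega-2)(\Omega+\nu)=0$. $\Box$

Let $\pi$ be the projector of $\mathfrak g\otimes\mathfrak g$ on $Y$. A vector $f$ is *extremal* if $\pi(f\otimes f)=f\otimes f$, or equivalently if
$$[f,[f,b]]=-2(f,b)f. \tag{3.2}$$
Since $\pi$ is invariant, these equations may be differentiated in the direction $[f,a]$. Doing so in (3.2) and using the Jacobi identity gives Premet's identity
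$$[[f,a],[f,b]]=(f,a)[f,b]-(f,b)[f,a]-(f,[a,b])f. \tag{3.3}$$

The *covariant* of a morphism $\Phi:A\to\mathfrak g^{\otimes k}\otimes\mathfrak g$ is obtained by contracting its first $k$ factors with an extremal variable $f$. It vanishes exactly when $\Phi$ is a sum of terms $(1-\pi_{ij})\Psi$ with $i<j\le k$.

The operator $X_k=\sum_{i\le k}\Omega_{i,k+1}$ commutes with these $\pi_{ij}$, so it acts on covariants. The action is given by
$$X\big((f,w)\varphi\big)=(f,w)X\varphi-[[f,w],\varphi]. \tag{3.4}$$

**Lemma 4.** *Put*
$$r_k(X)=(X-k+1)(X+\nu)(X+h)(X+h+k)(X+2h+2k-2).$$
*Then $r_k(X_k)(1-\pi_{i,k+1})$ has covariant zero for every $i\le k$.*

**Proof.** Write $S(f)$ for the covariant of $S\in Y'$. Let $K_j$ consist of the combinations of $\gamma_j,\dots,\gamma_5$ below, with coefficients polynomial in $f$ and with arbitrary substitutions for the parameters. Put $K_6=0$. We claim that, modulo $K_{j+1}$,
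$$X\gamma_j\equiv\lambda_j\gamma_j,\qquad -[[f,w],\gamma_j]\equiv\mu_j(f,w)\gamma_j .$$

| $j$ | $\gamma_j$ | $\lambda_j$ | $\mu_j$ |
|---|---|---|---|
| 1 | $(f,a)b-(f,b)a$ | $0$ | $1$ |
| 2 | $S(f)$ | $-\nu$ | $0$ |
| 3 | $[f,a]$ | $-h$ | $0$ |
| 4 | $(f,a)[f,b]-(f,b)[f,a]$ | $-h-2$ | $-1$ |
| 5 | $f$ | $-2h$ | $-2$ |

The values $\lambda_3$ and $\lambda_5$ follow from the quadratic trace relation, and $\lambda_2$ from Lemma 3. The value $\mu_5$ is (3.2). The values $\mu_3,\mu_4,\lambda_4$ follow from (3.3) and (3.4).

For $\mu_2$, differentiate $(S,f\otimes f)=0$ to get $[f,S(f)]=0$. Hence $[[f,w],S(f)]=[f,[w,S(f)]]$, which lies in $K_3$.

For the first row, $X\gamma_1=-[f,[a,b]]\in K_3$. Moreover $-[[f,w],b]$ is the covariant of $\Omega(w\otimes b)$. Modulo $K_2$ it equals the covariant of $2\pi(w\otimes b)$, and hence $(f,w)b+(f,b)w$. This gives $\mu_1=1$.

By (3.4), $X$ acts on the degree $k$ part of $K_j/K_{j+1}$ by $\lambda_j+(k-\deg\gamma_j)\mu_j$. These numbers are the five roots of $r_k$, so $r_k(X)$ kills $K_1$ in degree $k$. Finally the covariant of $1-\pi_{i,k+1}$ lies in $K_1$, because $\ker\pi=\Lambda^2\mathfrak g\oplus Y'\oplus\mathbf 1$. $\Box$

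**Lemma 5.** *For $j\le5$, the partial trace of $X_k^j$ over the last factor is a polynomial in the Casimir operator of $\mathfrak g^{\otimes k}$. Its coefficients do not depend on $\mathcal C$.*

**Proof.** First, $\operatorname{tr}(\mathrm{ad}\,a_1\cdots\mathrm{ad}\,a_j)$ is a combination of forests for $j\le 5$. Indeed, exchanging two adjacent factors changes it by a shorter trace. The symmetrized trace vanishes for odd $j$, and is given by the relations for $j=0,2,4$.

The partial trace is therefore a combination of forests with at most five legs, acting on $\mathfrak g^{\otimes k}$ in some order. We use induction on the number of legs.

Exchanging two adjacent legs produces a diagram with one leg fewer. This diagram is a forest, or has a single cycle, of length at most $4$, which can be replaced by forests. So the order of the legs may be chosen freely.

Place next to each other the two ends of a single edge, or two legs which meet at a vertex. In the first case we get a factor of the Casimir operator. In the second, the pair is replaced by one leg, with a factor $\pm h$. $\Box$

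**Proposition 1.** *In type (L), two extremal vectors $e,f$ with $(e,f)=1$ can be adjoined.*

**Proof.** The operators $X_j$ are self-adjoint and commute, and $r_j(2j)\ne0$. Define
$$P_k=\prod_{j=1}^{k-1}\frac{r_j(X_j)}{r_j(2j)}\in\mathrm{End}(\mathfrak g^{\otimes k}).$$
By Lemma 4 and induction on $k$, we have $P_k(1-\pi_{ij})=0$ for all $i<j\le k$. By transposition, $(1-\pi_{ij})P_k=0$. Hence $\Omega_{ij}P_k=2P_k$, so $P_k$ is idempotent and the Casimir operator acts on it by a scalar.

Lemma 5 now shows that $\operatorname{tr}P_k$ is a complex number independent of $\mathcal C$. In the model, $P_k$ fixes the $k$-th tensor power of a highest weight vector. So $\operatorname{tr}P_k$ is a positive integer.

Suppose that a morphism $\varphi$ of $\mathcal C$ becomes zero. In the bigraded category where $e$ and $f$ are only required to be extremal, $\varphi$ is a multiple of $1-(e,f)$. Comparing degrees gives $(e,f)^k\varphi=0$ for some $k$.

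Since $P_k$ satisfies the extremality equations on both sides, we may substitute it for $e^{\otimes k}\otimes f^{\otimes k}$. We get $(\operatorname{tr}P_k)\varphi=0$, so $\varphi=0$. $\Box$

## 4 Splitting in characteristic zero

We say that one structure *reduces* to another if, after an extension, the second can be extracted from the first and determines it by formulas independent of $\mathcal C$. The number $m$ is the same throughout.

**Lemma 6.** *Type (L) reduces to type (C).*

**Proof.** Adjoin $e,f$ by Proposition 1 and put $H=[e,f]$. By (3.2), these vectors span a copy of $\mathfrak{sl}_2$ on which the form is nondegenerate.

On its orthogonal complement the operators satisfy $e^2=f^2=0$. Commuting these identities with $f$ and $e$ gives $He=e=-eH$ and $Hf=-f=-fH$. Hence $H^3=H$. The complement is therefore $\mathfrak g_{-1}\oplus M\oplus\mathfrak g_1$, where $M$ commutes with $\mathfrak{sl}_2$ and $x\mapsto\bar x=[f,x]$ is an isomorphism $\mathfrak g_1\to\mathfrak g_{-1}$.

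Put $V=\mathfrak g_1$. The relation $\operatorname{tr}(\mathrm{ad}\,H)^2=4h$ gives $\dim V=2h-4=6m+8$. Define a nondegenerate form by $[x,y]=\omega(x,y)e$, and put $\delta(x,y)=[x,\bar y]+[y,\bar x]\in M$. Then
$$[x,\bar y]=\tfrac12\big(\delta(x,y)-\omega(x,y)H\big).$$

Let $\rho:M\to\mathfrak{sp}(V)$ be the action, and put $d=\rho\delta$. The Jacobi identity for $x,\bar y,z$ reads
$$d(x,y)z-d(z,y)x=2\omega(x,z)y+\omega(x,y)z+\omega(y,z)x .$$
So the map $t$ of Definition 1 is symmetric. The form $q$ is symmetric too, since $d(x,y)\in\mathfrak{sp}(V)$. The derivation property holds because $M$ commutes with $e$ and $f$.

For $a\in M$, the quartic relation polarized in $H$ and $a$ gives $\operatorname{tr}\rho(a)^2=\nu(a,a)$. Invariance of the form gives $(a,\delta(x,y))=-2\omega([a,x],y)$, so $\delta$ is the adjoint of $\rho$. Thus $\delta\rho=\nu$, and (2.2) follows.

Finally $\rho$ identifies $M$ with the image of the idempotent $d/\nu$ of $\mathfrak{sp}(V)$. The formulas above then determine the bracket and the form of $\mathfrak g$. $\Box$

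**Lemma 7.** *Type (C) reduces to type (B).*

**Proof.** Adjoin $z$ with $q(z,z,z,z)=-3$. Put $z'=t(z,z,z)$, $D=d(z,z)$ and
$$e=\tfrac12(z+z'/3),\qquad f=z'/3-z .$$
By (3.1), $De=3e$, $Df=-3f$ and $\omega(e,f)=1$.

The derivation rule gives $0=[D,d(z,z)]=2d(z,z')$, and then $d(z',z')=-9D$. Hence
$$d(e,e)=d(f,f)=0,\qquad d(e,f)=-D .$$

For $u$ orthogonal to $e$ and $f$, we have $d(e,u)f=u-Du$ and $d(f,u)e=-u-Du$. Applying the derivation $d(e,u)$ to $d(f,f)=0$ gives $d(f,u-Du)=0$. Evaluating at $e$ gives $D^2u=u$.

The complement of $e,f$ is therefore a sum of eigenobjects $U_+\oplus U_-$. They are dual under $\langle x,\xi\rangle=\omega(x,\xi)$, and each has dimension $3m+3$. For $x\in U_+$ and $\xi\in U_-$ put
$$x^\#=\tfrac14t(f,x,x),\quad \xi^\#=\tfrac14t(e,\xi,\xi),\quad N(x)=\tfrac13\langle x,x^\#\rangle,\quad N^*(\xi)=\tfrac13\langle\xi^\#,\xi\rangle .$$

The nilpotent derivations $E=\frac12d(e,\xi)$ and $F=-\frac12d(f,x)$ act as follows, for $y\in U_+$ and $\eta\in U_-$:
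$$E:\ f\mapsto\xi,\quad \eta\mapsto\xi\times\eta,\quad y\mapsto-\langle y,\xi\rangle e,\quad e\mapsto0,$$
$$F:\ e\mapsto x,\quad y\mapsto-x\times y,\quad \eta\mapsto-\langle x,\eta\rangle f,\quad f\mapsto0 .$$
Their exponentials are automorphisms. So $d(v,v)=0$ holds for both
$$v=\exp(E)f=f+\xi+\xi^\#-N^*(\xi)e,\qquad v=\exp(F)e=e+x-x^\#+N(x)f .$$
The terms of degree four, evaluated at $f$ and at $e$ respectively, are the two adjoint identities.

The trace relation gives $\operatorname{tr}(EF)=-(m+4)\langle x,\xi\rangle$. The line of $e$ and the object $U_-$ each contribute $-\langle x,\xi\rangle$. The contribution of $U_+$ then gives the last relation of (B).

It remains to recover $q$. Only its components of $D$-weight zero can be nonzero. Those containing $e$ or $f$ are determined above. The remaining one is determined by the degree two term $d(\xi,\xi)=-2d(f,\xi^\#)$. $\Box$

**Lemma 8.** *Type (B) reduces to type (A).*

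**Proof.** Adjoin $c$ with $N(c)=1$ and put $\gamma=c^\#$. Then $\gamma^\#=c$ and $\langle c,\gamma\rangle=3$. Let $V_0\subset V$ be the annihilator of $\gamma$.

Expand the adjoint identity at $c+x$, with $x\in V_0$. The linear term is $\gamma\times(c\times x)=x$. Together with its dual, it shows that $\theta x=-c\times x$ is an isomorphism from $V_0$ to the annihilator of $c$. Define a nondegenerate form and a product on $V_0$ by
$$(x,y)=\langle y,\theta x\rangle,\qquad x^\#=\theta(xx)-\tfrac16(x,x)\gamma .$$
The form $(xy,z)$ is totally symmetric, being proportional to the polarization of $N$.

The terms of degrees two and three become
$$(\theta x)^\#=xx-\tfrac16(x,x)c,\qquad -\theta x\times x^\#=N(x)c-\tfrac12(x,x)x .$$
Substituting the polarized first identity in the second gives $x(xx)=\frac16(x,x)x$.

The last relation of (B), at $c$, reads
$$\tfrac43c+\tfrac13(3m+2)c-2\sum\varepsilon_i\varepsilon^i=(m+2)c,$$
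where the sum is over $V_0$. So this sum vanishes. The displayed formulas recover $N$ and $N^*$. $\Box$

A *composition algebra* is a unital algebra $O$ with a nondegenerate quadratic form $n(x)=\langle x,x\rangle$ such that $n(1)=1$ and $n(xy)=n(x)n(y)$.

**Lemma 9.** *Type (A) reduces to a composition algebra of dimension $m$.*

**Proof.** Adjoin $z$ with $(z,z)=2$ and $(zz,z)=0$. By the formulas of Lemma 2, $z$ and $zz$ span a subalgebra $\mathfrak h$ isomorphic to the traceless diagonal matrices $a=(a_1,a_2,a_3)$, with $z=(1,-1,0)$.

On $W=\mathfrak h^\perp$, equation (2.1) gives $2L_a^2+L_{aa}=\frac16(a,a)$, where $L$ denotes multiplication. So $a+\lambda1\mapsto\lambda-2L_a$ is a unital Jordan homomorphism $\mathbb C^3\to\mathrm{End}(W)$. Anticommuting idempotents are orthogonal, hence $W=W_1\oplus W_2\oplus W_3$ with $L_a=-a_i/2$ on $W_i$. Since $\operatorname{tr}L_a=0$, each $W_i$ has dimension $m$.

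Polarize (2.1) at $u\in W_i$, $v\in W_j$, $w\in W_k$ and pair it with $a$. We get $(a_i+a_j+a_k)(uv,w)=0$. Therefore $W_iW_i\subset\mathfrak h$, and $W_iW_j\subset W_k$ for distinct $i,j,k$.

The square $uu$ is determined by $(uu,a)=-\frac12a_i(u,u)$. It acts on $W_j$, for $j\ne i$, by $-\frac1{12}(u,u)$. With $n(u)=\frac18(u,u)$, equation (2.1) now gives
$$u(uv)=n(u)v,\qquad n(uv)=n(u)n(v).$$

Adjoin $u_1\in W_1$ and $u_2\in W_2$ of norm one. Multiplication by these vectors identifies $W_2$ and $W_1$ with $W_3$. The product $(x,y)\mapsto(u_2x)(u_1y)$ makes $W_3$ a composition algebra with unit $u_1u_2$, and this algebra determines the whole structure. $\Box$

**Lemma 10.** *After an extension, a composition algebra $O$ of dimension $m$ is isomorphic to the complex composition algebra of dimension $m$.*

**Proof.** We use the standard identities of [SV, Ch. 1]. Their proofs use only polarization and nondegeneracy, so they hold in $\mathcal C$.

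- The associator is alternating, and conjugation reverses products.
- For imaginary $a$, the multiplications $L_a$ and $R_a$ are skew-adjoint, and $L_a^2=-n(a)$.
- For a nondegenerate unital subalgebra $B$, elements $x,y\in B$ and $w\perp B$, the doubling formulas hold. In particular $wx=\bar xw$ and $x(yw)=(yx)w$.

Let $\Pi$ be the alternated product of $r$ operators $L_b$ with $b$ imaginary. Summing over dual bases of the imaginary part, the Clifford relations give
$$\sum L_{\varepsilon_i}\,\Pi\,L_{\varepsilon^i}=(-1)^{r+1}(m-1-2r)\,\Pi. \tag{4.1}$$

For $r=3$ the operator $\Pi$ is self-adjoint, so $\operatorname{tr}(R_w\Pi)=0$ for imaginary $w$. Separating the unit from the imaginary part in this trace and using (4.1), we get $(8-m)\langle\Pi1,w\rangle=0$. The imaginary part of $\Pi1$ is a nonzero multiple of the associator. So $O$ is associative if $m\neq8$.

In that case, apply (4.1) to a commutator of imaginary elements, once with $r=2$ and once with $r=1$. This gives $(m-4)[b,c]=0$, so $O$ is commutative if $m\le2$. If $O$ is commutative, (4.1) with $r=1$ gives $(m-2)b=0$. So the imaginary part vanishes if $m=1$.

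Now start with $B=\mathbf 1$. As long as $\dim B<m$, adjoin a unit vector of $B^\perp$ by Lemma 2 and double $B$. We obtain a subalgebra $B$ of dimension $m$ with the standard multiplication table, generated by the first few of $i,j,l$. It remains to show that $W=B^\perp$ is zero.

- If $m=8$, the elements $(ij)l$ and $i(jl)=-(ij)l$ act in the same way on $W$, because $x(yw)=(yx)w$.
- If $m=4$, associativity gives $(ij)w=i(jw)=(ji)w=-(ij)w$.
- If $m=2$, commutativity gives $iw=wi=-iw$.

In each case an invertible endomorphism of $W$ is zero, so $W=0$. $\Box$

**Theorem 1.** *Fix a type and $m$. Every structure of that type on a complex vector space is isomorphic to the model. The evaluation functor on $\mathcal S_{\mathbb C}$ is faithful.*

**Proof.** By Lemmas 6 to 10, there is a complex structure $V_0$ such that every structure of the given type becomes isomorphic to $V_0\otimes\mathbf 1$ after an extension.

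Apply this to a structure on a complex vector space. The isomorphism is an invertible matrix over the nonzero commutative algebra $\mathrm{End}(\mathbf 1)$. By the Nullstellensatz there is also an isomorphism over $\mathbb C$. This proves the first assertion and identifies $V_0$ with the model.

Apply it next to the generating structure of $\mathcal S_{\mathbb C}$. The resulting faithful functor is isomorphic to evaluation in the model followed by $U\mapsto U\otimes\mathbf 1$. Hence evaluation is faithful. $\Box$

## 5 The skein categories in large characteristic

### 5.1 Passage to almost all primes

Consider more generally a finite family $\tau$ of tensors on $V=\mathbb Q^n$. We view it as a point of a direct sum $E$ of *tensor spaces* $V^{\otimes a}\otimes V^{*\otimes b}$. Fix finitely many diagram relations with rational coefficients, satisfied by $\tau$ and including $\dim V=n$.

For a field $K$ of characteristic zero or large, these data define a skein category $\mathcal S_K$, a stabilizer $G_K\subset GL_n$ and an evaluation functor.

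**Theorem 2.** *Suppose that evaluation is faithful over $\mathbb C$, and that the orbit $GL_n(\mathbb C)\,\tau$ is closed. Then there is $p_0$ such that $\mathcal S_K\to\mathrm{Rep}(G_K)$ is fully faithful for every field $K$ of characteristic $0$ or $p>p_0$.*

Our main result is the following.

**Theorem 3.** *There is $p_0$ such that, for every field $K$ of characteristic $p>p_0$ and each of the sixteen structures of Definition 1, the evaluation functor is fully faithful. For $m=8$ it gives equivalences of symmetric tensor categories*
$$\mathcal S^{(A)}_K\simeq\mathrm{Tilt}(F_4),\quad \mathcal S^{(B)}_K\simeq\mathrm{Tilt}(E_6),\quad \mathcal S^{(C)}_K\simeq\mathrm{Tilt}(E_7),\quad \mathcal S^{(L)}_K\simeq\mathrm{Tilt}(E_8),$$
*where the groups are split and simply connected.*

Thus, for $p>p_0$, the relations evaluate every closed diagram. They also imply every identity between invariant tensors, whatever the number of strands.

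The theorem also gives a universal property. For any tensor category $\mathcal C$ over $K$, the symmetric tensor functors $\mathrm{Tilt}(E_8)\to\mathcal C$ correspond to the metric Lie algebras in $\mathcal C$ with
$$\dim\mathfrak g=248,\qquad \operatorname{tr}(\mathrm{ad}\,x)^2=60(x,x),\qquad \operatorname{tr}(\mathrm{ad}\,x)^4=36(x,x)^2 .$$
The same holds for the other three groups, with the structures (A), (B) and (C).

### 5.2 Proofs

Put $\Gamma=GL_n$ and $S=\mathrm{Sym}(E^*)$. We use three published facts, valid over every field.

1. The $\Gamma$-invariants of a tensor space are spanned by the oriented matchings. The relations between matchings are generated by the antisymmetrizer on $n+1$ strands [DP].
2. Tensor spaces have good filtrations, so their higher $\Gamma$-cohomology vanishes [Ja, II.4].
3. For a vector space $U$, the symmetric power $S^kU$ has a natural finite resolution by sums of modules $\Lambda^{k_1}U\otimes\dots\otimes\Lambda^{k_r}U$. It ends with
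$$\bigoplus_i U^{\otimes(i-1)}\otimes\Lambda^2U\otimes U^{\otimes(k-i-1)}\to U^{\otimes k}\to S^kU\to0 .$$
This is the Koszul property of the exterior algebra [Pr].

Call a $\Gamma$-module $M$ *acyclic* if $H^i(\Gamma,T\otimes M)=0$ for all $i>0$ and all tensor spaces $T$. Suppose that $M$ has a finite left resolution by acyclic modules. Breaking the resolution into short exact sequences, starting from the left, shows that $M$ is acyclic. It also shows that the resolution stays exact under $(T\otimes-)^\Gamma$.

**Lemma 11.** *Let $K$ have characteristic $0$ or $p>\max(2,\dim E)$. Let $\mathcal F_K$ be the category of diagrams subject only to $\dim V=n$ and to the vanishing of the antisymmetrizer on $n+1$ strands. Then $S$ is acyclic, and*
$$\mathrm{Hom}_{\mathcal F_K}(\mathbf 1,T)=(T\otimes S)^\Gamma$$
*for every tensor space $T$.*

**Proof.** A diagram with $k$ vertices is a matching, taken up to renumbering of the vertices. By fact 1, these diagrams span the coinvariants of the symmetric group on $k$ letters in $(T\otimes E^{*\otimes k})^\Gamma$.

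Every $\Lambda^jE^*$ is zero or a direct summand of $E^{*\otimes j}$, by the assumption on the characteristic. By fact 2, the resolution in fact 3 therefore consists of acyclic modules, for every $k$. So $S^kE^*$ is acyclic, and the resolution stays exact under $(T\otimes-)^\Gamma$. Its last three terms identify the coinvariants above with $(T\otimes S^kE^*)^\Gamma$. $\Box$

**Proof of Theorem 2.** We first work over $\mathbb Q$. Let $A=S/I$ be the coordinate ring of the closed orbit. Every finite-dimensional $\Gamma$-module is a summand of a sum of tensor spaces. So there are a finite sum $U_1$ of tensor spaces and an equivariant surjection $U_1\otimes S\to I$.

By Lemma 11, the corresponding element of $(U_1^*\otimes S)^\Gamma$ is a finite family $\sigma$ of combinations of diagrams. These evaluate to zero at $\tau$, and so does the antisymmetrizer on $n+1$ strands. By faithfulness they all vanish in $\mathcal S_{\mathbb Q}$. Each vanishing uses finitely many instances of the relations. Hence they all vanish in $\mathcal S_K$ outside finitely many characteristics.

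So $\mathcal S_K$ is a quotient of $\mathcal F_K/(\sigma)$ on tensor spaces, and it suffices to prove that evaluation is fully faithful on the latter category. By Lemma 11,
$$\mathrm{Hom}_{\mathcal F_K/(\sigma)}(\mathbf 1,T)=\operatorname{coker}\big((T\otimes U_1\otimes S)^\Gamma\to(T\otimes S)^\Gamma\big). \tag{5.1}$$

Over $\mathbb Q$, continue the presentation of $A$ to an equivariant resolution
$$0\to M\to U_\ell\otimes S\to\dots\to U_1\otimes S\to S\to A\to0, \tag{5.2}$$
where the $U_i$ are finite sums of tensor spaces. By Hilbert's syzygy theorem, we may stop when $M$ is projective over $S$. By reductivity, $M$ is then an equivariant direct summand of some $U_{\ell+1}\otimes S$.

These are finitely many data. They are therefore defined over a ring $R=\mathbb Z[1/D]$. After enlarging the integer $D$, generic freeness and the usual spreading out [EGA, §§6, 8, 11] allow us to assume that:

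- the complex (5.2) is exact over $R$;
- $M_R$ is still an equivariant summand of $U_{\ell+1}\otimes S_R$;
- $A_R$ is flat over $R$;
- the orbit map $\Gamma_R\to\operatorname{Spec}A_R$ is faithfully flat.

None of these choices depends on $T$.

Now let $K$ be a field over $R$ which satisfies Lemma 11 and lies outside the characteristics already excluded. A bounded exact complex of flat modules stays exact after base change. So (5.2) is, over $K$, a finite resolution of $A_K$ by acyclic modules. The cokernel (5.1) therefore equals $(T\otimes A_K)^\Gamma$.

The orbit map is faithfully flat, so $\operatorname{Spec}A_K=\Gamma_K/G_K$. Evaluation at $\tau$ thus identifies $(T\otimes A_K)^\Gamma$ with $T^{G_K}$. This holds for every $T$, and full faithfulness follows by duality. $\Box$

**Proof of Theorem 3.** By Theorem 1, evaluation is faithful over $\mathbb C$. The orbit of the model is the set of all complex solutions of the relations, so it is closed. Theorem 2 then gives full faithfulness for each of the sixteen structures.

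Let $m=8$. The identification of $G$ with the split simply connected group spreads out to almost all primes. For $p$ large, $V$ is an irreducible Weyl module, so $V$ and $V^*$ are tilting. Tensor products and summands of tilting modules are tilting [Ja, II.E]. Hence evaluation takes values in $\mathrm{Tilt}(G_K)$.

Over $\mathbb Q$ the representation $V$ is faithful, so each fundamental representation is the image of an idempotent on a tensor space. For $p$ large, these finitely many idempotents can be reduced modulo $p$. Their images are tilting modules $V_i$ with the fundamental characters.

The indecomposable tilting module of highest weight $\sum\lambda_i\varpi_i$ is a summand of $\bigotimes V_i^{\otimes\lambda_i}$. Since $\mathcal S_K$ is idempotent complete and evaluation is fully faithful, every tilting module lies in its essential image. $\Box$
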